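\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Unitary completions]{Positive definite matrices, unitary completions and wavelets in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

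\begin{abstract}
We solve the matrix extension problem in up to three variables: every isometric matrix of complex trigonometric polynomials, of any size, can be completed to a unitary one. More generally, every positive definite matrix of such polynomials with constant determinant has a square polynomial spectral factor. It follows that, for every dilation matrix, a compactly supported orthonormal scaling function on $\R^3$ has compactly supported orthonormal wavelets, and that every periodic projection of finite range on $\Z^3$ has a compactly supported orthonormal Wannier basis. The proof rests on two results valid in any number of variables: a strong approximation theorem for paraunitary matrices and a theorem on the removal of denominators.
\end{abstract}
\maketitle
\tableofcontents

\section{\label{Intro}Introduction}
In the design of wavelets and filter banks one usually constructs the low-pass filter first and looks for the high-pass filters afterwards. If the wavelets are to be orthonormal and compactly supported, the second step is a question of algebra, known as the matrix extension or paraunitary completion problem. A column of $N$ trigonometric polynomials in $d$ variables has length one at each point of the torus. Is it the first column of a unitary matrix of trigonometric polynomials? We prove that it is, for every $N$, when $d\leq3$. This comes from our main result, theorem \ref{main}, which is a unitary version of the Quillen--Suslin theorem: \emph{for $d\leq 3$, a matrix $H$ of trigonometric polynomials which is positive definite on $\T^d$ and has constant determinant equals $X^*X$ for a square matrix $X$ of trigonometric polynomials.}

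Our starting point is the paper of Dutkay \cite{Dut}, where Kolmogorov's factorization of positive definite maps is used to dilate normalized tight frames to orthonormal bases with the same structure (see also \cite{HL}). The dilation theorem for wavelets proved there takes the high-pass filters as given. Measurable high-pass filters always exist, and so do measurable factorizations, but they do not preserve compact support. Theorem \ref{main} is a Kolmogorov factorization which preserves both translation invariance and finite support.

The extension problem is classical for $d=1$ (see \cite{Vai}, \cite{LLS}) and it has an explicit solution for $N=2$. Riemenschneider and Shen \cite{RiSh} gave a formula for symmetric dyadic filters when $d\leq3$. In general the Quillen--Suslin theorem provides an invertible completion \cite{JM}, which need not be unitary, while a reflection provides a unitary completion, which has denominators. Skopina \cite{Sko} records the problem as open and avoids it by adding a zero entry, which leads to tight frames instead of bases. The same question arises in solid state physics. Sathe, Harper and Roy \cite{SHR}, \cite{SR} showed that a projection of finite range on $\Z$ has a compactly supported orthonormal Wannier basis, and it is suggested in \cite{SHR} that this may fail in higher dimensions. For projections of rank one see \cite{LLG}. The corresponding statement for positive definite quadratic forms over $\R[x,y]$ is false, by an example of Parimala \cite{Par}.

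Section \ref{Lattices} contains the notation and the results that we quote. In section \ref{Congruence} we construct $2\times2$ unitary polynomial matrices which are equal to the identity on an arbitrary hypersurface. They take the place of the Fej\'er--Riesz lemma, which is not available in several variables. In section \ref{Approximation} we deduce a strong approximation theorem (theorem \ref{SA}), following the plan of the proof of Kneser and Platonov for number fields (see \cite[chapter 7]{PR}).

In section \ref{Denominators} we show that a rational spectral factor with separable denominators can be replaced by a polynomial one (theorem \ref{descent}). We use Quillen's patching argument \cite{Qui} and the idea, due to Fedorov and Panin \cite{FP}, of trivializing a fibre of a bundle on a projective line by a modification along an auxiliary divisor. Up to this point $d$ is arbitrary.

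In section \ref{Wandering} we produce the rational factor for $d\leq3$, by an algebraic form of the Wold decomposition. The last section gives the consequences for frames and wavelets.

\section{\label{Lattices}Positive definite matrices and lattices}
Let $R=R_d=\C[z_1^{\pm1},\dots,z_d^{\pm1}]$, with field of fractions $F$. Complex conjugation of functions on $\T^d$ is the involution $f\mapsto\bar f$ which conjugates the coefficients and inverts the variables. We write $|f|^2=f\bar f$ for $f\in F$, and $X^*=\bar X^T$ for matrices. Elements of $R$ can be evaluated at all points of $(\C^*)^d$.

If $S$ is a commutative $\C$-algebra with an antilinear involution, $S_h$ denotes its self-adjoint part, so that $S=S_h\oplus iS_h$. We write $U_n(S)$ and $SU_n(S)$ for the unitary and special unitary groups. A positive unit of $R$ is a constant, so our results are trivial for matrices of size one, and we assume $n\geq2$ in the proofs.

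\begin{definition}
A ring $S$ is \emph{admissible} if it is obtained from $R_d$ by inverting some of the elements $|z_j-c|^2$, where $1\leq j\leq d$ and $0<|c|<1$. The ring obtained by inverting all of them is denoted by $\Lambda_d$.
\end{definition}

An admissible ring is generated as an algebra by the variables, by Blaschke factors $(z_j-c)/(1-\bar cz_j)$, and by their inverses. It is therefore spanned over $\C$ by its elements $w$ with $|w|^2=1$.

\begin{definition}
A \emph{lattice} over an admissible ring $S$ is a finitely generated projective submodule $L\subset F^n$ such that
$$L=\{x\in F^n\,|\,y^*x\in S\mbox{ for all }y\in L\}.$$
It is \emph{standard} if it has an orthonormal basis.
\end{definition}

If $H\in GL_n(S)$ and $H=X^*X$ with $X\in GL_n(F)$, then $XS^n$ is a lattice. It is standard if and only if $H=Y^*Y$ for some $Y\in GL_n(S)$.

\begin{definition}
Let $B$ be a commutative $\C$-algebra with an antilinear involution. Two vectors $v,v'\in B^n$ form a \emph{hyperbolic pair} if $v^*v=v'^*v'=0$ and $v'^*v=1$. The matrices
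$$1+ib\,vv^*\in SU_n(B),\quad(b\in B_h),$$
are then called \emph{transvections}.
\end{definition}

\begin{example}\label{split}
Suppose $B=B_1\times B_2$ and the involution exchanges the factors. Projection on the first factor identifies $U_n(B)$ with $GL_n(B_1)$. For $j\neq k$ the vectors $(e_j,e_k)$ and $(e_k,e_j)$ form a hyperbolic pair, and the corresponding transvections are the elementary matrices $1+\beta e_je_k^T$, $\beta\in B_1$.
\end{example}

Besides standard commutative algebra and the basic facts about vector bundles on $\PP^1$, we use three classical theorems.
\begin{enumerate}
\item[(S)] Finitely generated projective $R_d$-modules are free \cite{Swa}.
\item[(W)] In the function field of an irreducible real algebraic curve without real points, every element is a sum of two squares \cite{Wit}.
\item[(D)] Over a field of characteristic zero with a nontrivial involution, the special unitary group of a nondegenerate isotropic Hermitian form is generated by transvections \cite[chapter II]{Die}.
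\end{enumerate}

\section{\label{Congruence}Congruence subgroups}
Throughout this section we fix a point $\xi\in(\C^*)^d$.

\begin{definition}
An element $p\in R$ is \emph{good} if there is $\gamma\in SU_2(R)$ with $\gamma\equiv1\pmod p$ and $\gamma(\xi)\neq\pm1$.
\end{definition}

A good element does not vanish at $\xi$. Units are good, and so are the divisors and the conjugate of a good element.

\begin{proposition}\label{good}
\begin{enumerate}
\item[(i)] A product of good elements is good.
\item[(ii)] Let $p,q\in R$, with $q$ good. If there is $V\in SU_2(F)$ such that $V-1\in(p/q)M_2(R)$ and $V(\xi)\neq\pm1$, then $p$ is good.
\item[(iii)] Let $p,q$ be good and suppose that $u=p/q$ satisfies $u\bar u=1$. If $c\neq0$ is real and $|u(\xi)+u(\xi)^{-1}|<|c+c^{-1}|$, then $p-cq$ is good.
\end{enumerate}
\end{proposition}

\begin{proof}
If $a,b\in SL_2(\C)$ are not central, there is $k\in SU_2(\C)$ such that the commutator of $a$ and $kbk^{-1}$ is not central. Otherwise the commutator would be central for all $k\in SL_2(\C)$, by Zariski density, and this contradicts the simplicity of $PSL_2(\C)$. We also have the identity
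\begin{equation}\label{comm}
V\gamma V^{-1}\gamma^{-1}-1=\bigl((V-1)(\gamma-1)-(\gamma-1)(V-1)\bigr)V^{-1}\gamma^{-1}.
\end{equation}
For (i), let $V$ and $\gamma$ correspond to two good elements. Conjugate $\gamma$ by a constant so that the commutator is not central at $\xi$, and use (\ref{comm}).

For (ii), do the same with $\gamma\equiv1\pmod{q^2}$. The matrix $V^{-1}$ is the adjugate of $V$ and has entries in $q^{-1}R$, so (\ref{comm}) lies in $pM_2(R)$.

For (iii), let $k$ be a real rotation whose cosine is $-1/(c+c^{-1})$, and put $Y=k\diag(u,u^{-1})$. Then
$$\tau=\operatorname{tr}Y=-\frac{u+u^{-1}}{c+c^{-1}},\qquad Y^3=(\tau^2-1)Y-\tau.$$
As a Laurent polynomial in $u$, the matrix $Y^3-1$ vanishes at $u=c$. Hence it lies in $(p-cq)(pq)^{-m}M_2(R)$ for some $m$. Since $|\tau(\xi)|<1$, neither $Y(\xi)$ nor $Y(\xi)^3$ is scalar. Now apply (i) and (ii).
\end{proof}

\begin{theorem}\label{cong}
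If $f\in R$ is self-adjoint and $f(\xi)\neq0$, then there is $\gamma\in SU_2(R)$ such that $\gamma\equiv1\pmod f$ and $\gamma(\xi)\neq\pm1$.
\end{theorem}

\begin{proof}
We claim that, if $\phi\in R$ and $\bar\phi=-\phi$, then $\phi+\kappa$ and $\phi-\kappa$ are good for all large real $\kappa$. Such a $\phi$ is a finite sum of terms $\lambda(x-x^{-1})$, where $\lambda>0$ and $x$ is a monomial with coefficient of modulus one. We use induction on the number of terms, the case $\phi=0$ being clear. The inductive step is modelled on the Schur algorithm.

Let $\phi=\phi_0+\lambda(x-x^{-1})$, where the claim holds for $\phi_0$. Define $\alpha\in(0,1)$ by $2\kappa\alpha=\lambda(1-\alpha^2)$, so that $\alpha\to0$ as $\kappa\to\infty$. All the following statements are for large $\kappa$.

By proposition \ref{good}(iii) with $u=x$, the elements $x-\alpha$ and $1-\alpha x$ are good. Hence so are
$$P=(\phi_0+\kappa)(x-\alpha),\qquad Q=(\phi_0-\kappa)(1-\alpha x).$$
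The quotient $P/Q$ has modulus one on $\T^d$ and its value at $\xi$ tends to $-x(\xi)$. By (iii) with $c=-\alpha$ and $c=-1/\alpha$, the elements
$$P_1=P+\alpha Q,\qquad Q_1=x^2(Q+\alpha P)$$
are good. Again $P_1/Q_1$ has modulus one on $\T^d$, and its value at $\xi$ tends to $-1/x(\xi)$. So $P_1-\alpha Q_1$ is good. But
\begin{align*}
P_1-\alpha Q_1&=(1-\alpha^2x^2)P+\alpha(1-x^2)Q\\
&=(1-\alpha x)\bigl((1-\alpha^2)x(\phi_0+\kappa)+2\kappa\alpha(x^2-1)\bigr)\\
&=(1-\alpha x)(1-\alpha^2)\,x\,(\phi+\kappa).
\end{align*}
Therefore $\phi+\kappa$ and its conjugate $\kappa-\phi$ are good, which proves the claim.

Now take $\phi=if$, $u=(\kappa+\phi)/(\kappa-\phi)$ and $V=\diag(u,u^{-1})$. Then $V-1$ lies in $f(\kappa^2-\phi^2)^{-1}M_2(R)$ and $u(\xi)\neq\pm1$. By proposition \ref{good}(ii), $f$ is good.
\end{proof}

\begin{remark}
Take $f=|p|^2$ and conjugate $\gamma$ by a constant, if necessary, so that it is not diagonal. We find that, for every nonzero $p\in R_d$, the equation $|a|^2+|pb|^2=1$ has a solution in $R_d$ with $b\neq0$.
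\end{remark}

\section{\label{Approximation}An approximation theorem}
Let $S$ be admissible and let $\theta\in S_h$ be nonzero and not a unit. We denote $\theta$-adic completions by a hat and put $B=\widehat S[1/\theta]$. The sets $\theta^k\widehat S$ are a basis of neighborhoods of $0$ in $B$. The subring $S[1/\theta]$ is dense, the group of units of $B$ is open, and inversion is continuous. The subgroups
$$K_k=\{g\in SU_n(\widehat S)\,|\,g\equiv1\pmod{\theta^k}\},\quad(k\geq1),$$
are a basis of neighborhoods of $1$ in $SU_n(B)$.

\begin{theorem}\label{SA}{\bf [Strong approximation]}
For every $d$ and every $n\geq2$, the closure of $SU_n(S[1/\theta])$ in $SU_n(B)$ contains $K_1$ and all transvections.
\end{theorem}

\begin{proof}
For $f\in1+\theta S_h$, let $\Gamma_f$ be the group of those $\gamma\in SU_n(S[1/\theta])$ which are congruent to $1$ modulo $f$. Let $G$ be the intersection of the closures of all the $\Gamma_f$. We prove the theorem with $G$ in place of the closure of $\Gamma_1$.

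First we show that $K_1\subset G$. Let $\fg$ be the real Lie algebra $\mathfrak{su}(n)$. The map $1+\theta^kX\mapsto X$ embeds $K_k/K_{k+1}$ in $\fg\otimes_\R(S_h/\theta S_h)$. Let $\mathfrak a$ be the image of $\Gamma_f\cap K_k$. By successive approximation, it suffices to prove that $\mathfrak a=\fg\otimes(S_h/\theta S_h)$ for all $f$ and $k$.

The additive group $\mathfrak a$ is invariant under conjugation by $U_n(S)$. Put $r_w=\Ad\diag(w,1,\dots,1)$. For $w\in\T$ we have $2-r_w-r_{\bar w}=(2-w-\bar w)\Pi$, where $\Pi$ is a fixed nonzero projection on $\fg$. So the ring generated by $\Ad U_n(\C)$ contains $\R\Pi$. The real span of this ring is the simple algebra $\End_\R\fg$, because the adjoint representation is absolutely irreducible. The ring contains the two-sided ideal generated by $\Pi$ in this algebra, so it is all of $\End_\R\fg$. It follows that $\mathfrak a=\fg\otimes I$ for a real subspace $I$ of $S_h/\theta S_h$. For $w\in S$ with $|w|^2=1$, invariance under $r_w$ shows that $I$ is stable under multiplication by the real and imaginary parts of $w$. These elements span $S_h$, so $I$ is an ideal.

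Put $u=(1+i\theta^k)/(1-i\theta^k)$ and $D=1+\theta^{2k}$. Let $V$ be a conjugate of $\diag(u,\bar u,1,\dots,1)$ by an element of $U_n(\C)$. Then $V\equiv1+\theta^kX\pmod{\theta^{k+1}}$, where $X\in\fg$ is constant, and the matrices $X$ obtained in this way span $\fg$. The entries of $V^{\pm1}$ are in $D^{-1}S$. So, if $\gamma\in SU_n(S)$ and $\gamma\equiv1\pmod{fD^2}$, the commutator $V\gamma V^{-1}\gamma^{-1}$ belongs to $\Gamma_f\cap K_k$. Its image in $\mathfrak a$ is $X-\gamma X\gamma^{-1}$.

If $I$ were a proper ideal, all these $\gamma$ would therefore be scalar modulo some maximal ideal $\mathfrak m$ of $S$ containing $\theta$. Multiply $fD^2$ by a unit of $S_h$ to obtain $f_0\in R_h$. Since $f_0\notin\mathfrak m$, the prime ideal $\mathfrak m\cap R$ has a zero $\xi$ with $f_0(\xi)\neq0$. Theorem \ref{cong}, applied in a $2\times2$ block, gives a $\gamma$ which is not scalar at $\xi$, hence not scalar modulo $\mathfrak m$. This contradiction proves that $K_1\subset G$.

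Next let $g\in1+\theta S_h$, which is a unit of $\widehat S$, and let $t\in U_n(S[1/\theta g])$. For large $m$ we have $t\Gamma_{fg^m}t^{-1}\subset\Gamma_f$, so $tGt^{-1}\subset G$. As $G$ is closed, the same holds for all limits of such matrices $t$.

Let $v,v'\in B^n$ be a hyperbolic pair. Let $\tau\in U_n(B)$ multiply $v$ by $\theta^{-1}$, multiply $v'$ by $\theta$, and fix the vectors orthogonal to both. We check that $\tau$ is such a limit. The matrix $1+\tau$ is invertible over $B$, the matrix $Z=(1-\tau)(1+\tau)^{-1}$ is skew-adjoint, and $\tau=(1-Z)(1+Z)^{-1}$. Approximate $Z$ by a skew-adjoint matrix $Z_0$ over $S[1/\theta]$. Then $t=(1-Z_0)(1+Z_0)^{-1}$ is unitary and approximates $\tau$. Write $\det(1+Z_0)=c\,\theta^{-j}$ with $c\in S$. Since $c$ is a unit of $B$, it divides some $\theta^l$ in $\widehat S$. Reducing modulo $\theta^{l+1}$, we see that it divides $\theta^l(1+\theta b)$ in $S$, for some $b\in S$. So $t$ has entries in $S[1/\theta g]$ with $g=|1+\theta b|^2$, as required.

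Finally, for $b\in B_h$ and large $k$,
$$1+ib\,vv^*=\tau^k\bigl(1+i\theta^{2k}b\,vv^*\bigr)\tau^{-k}\in\tau^kK_1\tau^{-k}\subset G.$$
\end{proof}

\begin{corollary}\label{modify}
Let $L,L'$ be lattices over $S$ with $L[1/\theta]=L'[1/\theta]$. Suppose that $\widehat{L'}=T\widehat L$, where $T$ is a product of transvections of the Hermitian module $L\otimes_SB$. Then $L$ is standard if and only if $L'$ is.
\end{corollary}

\begin{proof}
The hypothesis is symmetric. If $L$ is standard, an orthonormal basis lets us assume $L=S^n$. By theorem \ref{SA} there is $\gamma\in SU_n(S[1/\theta])$ with $T^{-1}\gamma\in K_1$. The projective modules $\gamma L$ and $L'$ agree after inverting $\theta$ and after completion, so they are equal.
\end{proof}

\section{\label{Denominators}Removal of denominators}
A pole along $y=c$ can be moved to $y=0$, where it does no harm, by a M\"obius transformation. We show that this does not affect whether a lattice is standard.

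\begin{proposition}\label{onevar}
Let $S$ be a finitely generated admissible ring and let $y$ be a further variable, with $\bar y=y^{-1}$. Let $p=\prod_{j=1}^r|y-c_j|^2$, where the $c_j$ are distinct and $0<|c_j|<1$. If $L$ is a lattice over $S[y^{\pm1}]$ and $L[1/p]=S[y^{\pm1},1/p]^n$, then $L$ is standard.
\end{proposition}

\begin{proof}
We use induction on $r$; there is nothing to prove for $r=0$. Let $Y=\operatorname{Spec}S$. The involution extends to $\PP^1\times Y$ and exchanges $y=0$ and $y=\infty$. Extend $L$ to a self-dual vector bundle $\cL$ on $\PP^1\times Y$ which equals $\cO^n$ away from the divisors $y=c_j$ and $y=1/\bar c_j$.

Let $\varepsilon$ be a product of elementary matrices over $S[y^{\pm1}]$. We denote by $\cL^\varepsilon$ the self-dual bundle which equals $\cL$ for $y\neq0,\infty$, equals $\varepsilon\cO^n$ near $y=0$, and equals $(\varepsilon^*)^{-1}\cO^n$ near $y=\infty$.

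{\it Step 1. For each closed point $\xi\in Y$ there is $\varepsilon$ such that $\cL^\varepsilon$ is trivial on $\PP^1\times\{\xi\}$.}

Suppose first that $\xi$ is on the torus. The fibre $\cL_\xi$ has degree $0$, by self-duality. For a global section $x$ of $\cL_\xi$, the function $x^*x$ is regular on $\PP^1$, hence constant. So if $x$ vanishes at $y=1$, it vanishes on the unit circle and is zero. Thus $\cL_\xi$ has no summand of positive degree. It is trivial, and we take $\varepsilon=1$.

Now let $\xi$ be off the torus. Since $Y$ is connected, $\cL_\xi$ still has degree $0$. Choose a basis of $\cL_\xi$ over $\PP^1\setminus\{0\}$. Its span over the local ring of $\PP^1$ at $0$ has a triangular basis $\varepsilon_0$, with entries in $\C[y^{\pm1}]$ and powers of $y$ on the diagonal. Replacing the stalk at $0$ by this span makes the bundle trivial. Comparing degrees, we get $\det\varepsilon_0=1$. The ring $\C[y^{\pm1}]$ is Euclidean, so $\varepsilon_0$ is a product of elementary matrices. As $\xi$ is not fixed by the involution, there is $\chi\in S$ with $\chi(\xi)=1$ and $\bar\chi(\xi)=0$. Multiply the off-diagonal entry of each elementary factor by $\chi$, and call the product $\varepsilon$. At $\xi$ we have $\varepsilon=\varepsilon_0$ and $\varepsilon^*=1$, which proves step 1.

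The points of $Y$ over which $\cL^\varepsilon$ is trivial form an open set, invariant under the involution. So there is $\theta\in S_h$, with $\theta(\xi)\neq0$, such that all fibres over $\{\theta\neq0\}$ are trivial. By cohomology and base change \cite[III.12]{Har}, $\cL^\varepsilon$ is pulled back from the base over this set. Hence it has a basis $U$ over $\PP^1\times\{\theta\neq0\}$ with $U=1$ at $y=1$. The matrix $U^*U$ is regular on each $\PP^1$, so $U^*U=1$.

{\it Step 2. A family of lattices.}

For $\zeta\in\T$ and self-adjoint $t$, put
$$g_t(y)=\frac{(1+it)y-it\zeta}{it\bar\zeta y+1-it}=\frac{s}{y\bar s},\qquad s=(1+it)y-it\zeta.$$
This transformation has determinant $1$ and commutes with the involution, and $g_0(y)=y$. Fix $\zeta$ and a real number $t_1$ such that $g_{t_1}(0)=c_1$. For $t\in S_h$, let $L(t)$ and $L^\varepsilon(t)$ be the lattices over $S[y^{\pm1}]$ obtained by pulling back $\cL$ and $\cL^\varepsilon$ by $g_t$ and restricting to $y\neq0,\infty$. Then $L(0)=L$. The lattice $L(t_1)$ satisfies the hypothesis of the proposition with the $r-1$ points $g_{t_1}^{-1}(c_j)$, $j\geq2$, so it is standard.

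The lattices $L(t)$ and $L^\varepsilon(t)$ agree after inverting $|s|^2$. Suppose this element is not a unit. The elements $s$ and $\bar s$ generate the unit ideal, because $g_t$ has determinant $1$. So the completion at $|s|^2$ is a product of two rings, as in example \ref{split}. On the first factor the two lattices differ by $\varepsilon(g_t(y))$, a product of elementary matrices. By corollary \ref{modify},
\begin{equation}\label{equiv}
L(t)\mbox{ is standard if and only if }L^\varepsilon(t)\mbox{ is standard},\quad(t\in S_h).
\end{equation}

{\it Step 3. Patching.}

Take $\varepsilon,\theta,U$ as in step 1, and for the moment let $t,t'$ be self-adjoint indeterminates. Consider the module
$$\mathcal H=\operatorname{Hom}\bigl(L^\varepsilon(t),L^\varepsilon(t+t')\bigr)$$
over $S[y^{\pm1},t,t']$. The unitary matrix $\psi=U(g_{t+t'}(y))\,U(g_t(y))^{-1}$ belongs to $\mathcal H[1/\theta]$ and is the identity at $t'=0$. The modules involved are projective, so the identity of $L^\varepsilon(t)$ lifts from $\mathcal H/t'\mathcal H$ to some $\psi_0\in\mathcal H$. Therefore
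$$\psi=\psi_0+t'\theta^{-m}\psi_1$$
for some $m$ and some $\psi_1\in\mathcal H$. Now substitute any element of $S_h$ for $t$, and $\theta^mb$ for $t'$, with $b\in S_h$. We obtain a unitary matrix which maps $L^\varepsilon(t)$ into $L^\varepsilon(t+\theta^mb)$. It is onto, because both lattices are self-dual.

Let $J$ be the set of those $\delta\in S_h$ such that, for all $t,b\in S_h$, the lattice $L(t)$ is standard if and only if $L(t+\delta b)$ is. This is an ideal of $S_h$. By (\ref{equiv}) and the last paragraph it contains $\theta^m$, which does not vanish at $\xi$. As $\xi$ was arbitrary, $JS=S$, and so $J=S_h$. Since $L(t_1)$ is standard, so is $L(0)$.
\end{proof}

\begin{theorem}\label{descent}
Let $d$ be arbitrary and let $H\in GL_n(R_d)$. If $H=X^*X$ for some $X\in GL_n(\Lambda_d)$, then $H=X^*X$ for some $X\in GL_n(R_d)$.
\end{theorem}

\begin{proof}
The given $X$ is invertible over $R_d[1/p_1\cdots p_d]$, where $p_j$ is a finite product of elements $|z_j-c|^2$. Put $y=z_1$ and write $R_d[1/p_2\cdots p_d]=S[y^{\pm1}]$. By proposition \ref{onevar} the lattice $XS[y^{\pm1}]^n$ is standard, so $X$ can be chosen invertible over $R_d[1/p_2\cdots p_d]$. Repeat with $z_2,\dots,z_d$.
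\end{proof}

\section{\label{Wandering}Wandering subspaces and spectral factorization}
In this section $\Lambda=\Lambda_{d-1}$, $z=z_d$, and $H\in GL_n(R_d)$ is positive definite at every point of $\T^d$. We write $H(1)\in GL_n(R_{d-1})$ for its value at $z=1$. On $M=\Lambda[z^{\pm1}]^n$ consider the $\Lambda$-valued Hermitian form
$$[x,x']=\mbox{the coefficient of }z^0\mbox{ in }x'^*Hx.$$
Multiplication by $z$ preserves it. Since $H$ is invertible, $x\mapsto[x,\cdot\,]$ identifies $M$ with the antilinear functionals which vanish on all but finitely many of the vectors $z^je_l$. Put $M_{\geq k}=z^k\Lambda[z]^n$ and $M_{\leq k}=z^k\Lambda[z^{-1}]^n$.

\begin{definition}
A \emph{half-space} is a direct summand $E$ of the $\Lambda$-module $M$ such that $zE\subset E$ and $M_{\geq k}\subset E\subset M_{\geq-k}$ for some $k$. Let $\Lambda'$ be a localization or a quotient of $\Lambda$, compatible with the involution. We say that $E$ \emph{splits} over $\Lambda'$ if $M=E\oplus E^\perp$ after extension of scalars to $\Lambda'$.
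\end{definition}

The module $M/E^\perp$ consists of the antilinear functionals on $E$ which vanish on some $M_{\geq l}$. It is projective, so $E^\perp$ is a direct summand and its formation commutes with extension of scalars. For large $l$ we have $M_{\leq-l}\subset E^\perp\subset M_{\leq l}$. Addition then defines a map
\begin{equation}\label{delta}
\Delta:\ E/M_{\geq l}\,\oplus\,E^\perp/M_{\leq-l}\longrightarrow M/(M_{\geq l}\oplus M_{\leq-l})
\end{equation}
of finitely generated projective modules. Over any $\Lambda'$, its kernel is the radical $E\cap E^\perp$ and its cokernel is $M/(E+E^\perp)$.

If $\Lambda'$ is a field or a product of two fields, then $E^{\perp\perp}=E$, so the form puts the kernel and the cokernel in duality. At a point of $\T^{d-1}$ the form is positive definite and both vanish. In particular the two sides of (\ref{delta}) have the same rank.

\begin{proposition}\label{wold}
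Suppose $E$ splits over $\Lambda'=\Lambda[1/\theta]$, where $0\neq\theta\in\Lambda_h$. Over $\Lambda'$ put $W=z^{-1}E\cap E^\perp$. Then $z^{-1}E=E\oplus W$, and $W$ is isometric to $\Lambda'^n$ with the form $H(1)$. If $W$ has an orthonormal basis, then $H=X^*X$ with $X\in GL_n(\Lambda'[z^{\pm1}])$.
\end{proposition}

\begin{proof}
The first assertion is clear. Iterating it, we get the orthogonal decomposition
$$z^{-k}E=z^kE\oplus\bigoplus_{j=1-k}^kz^jW.$$
A given $x\in M$ lies in $z^{-k}E$ and is orthogonal to $z^kE$ when $k$ is large. Hence $M$ is the orthogonal direct sum of the modules $z^jW$, $j\in\Z$. This means that $M=W\otimes\Lambda'[z^{\pm1}]$ and that $w'^*Hw=[w,w']$ for $w,w'\in W$. Setting $z=1$ gives the isometry. An orthonormal basis of $W$ gives the columns of an invertible matrix $Y$ with $Y^*HY=1$.
\end{proof}

\begin{theorem}\label{main}{\bf [Spectral factorization]}
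Let $d\leq3$ and let $H\in GL_n(R_d)$ be positive definite at every point of $\T^d$. Then $H=X^*X$ for some $X\in GL_n(R_d)$.
\end{theorem}

\begin{proof}
We use induction on $d$, the case $d=0$ being linear algebra. By induction $H(1)$ factors, so the module $W$ of proposition \ref{wold} always has an orthonormal basis. By that proposition and theorem \ref{descent}, it is enough to find a half-space which splits over $\Lambda$.

Start with any half-space $E$, for instance $M_{\geq0}$. The primes of $\Lambda$ at which $\Delta$ is not invertible form a closed set which contains no point of $\T^{d-1}$. All other points of $(\C^*)^{d-1}$ were removed in forming $\Lambda$. So the set is empty if $d\leq2$, and these cases are proved.

Let $d=3$ and suppose that the set is not empty. It consists of finitely many ideals $p\Lambda$, where $p\in R_2$ is irreducible and has no zeros on $\T^2$. These ideals are maximal. There are two cases.
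\begin{itemize}
\item If $p$ and $\bar p$ are not associates, put $\pi=|p|^2$. Then $k_\pi=\Lambda/\pi\Lambda$ is a product of two fields.
\item If $\bar p$ is a constant multiple of $z^\beta p$, then $\beta$ is $-2$ times the vector of winding numbers of $p$ on $\T^2$. So $p$ has an associate $\pi$ which is positive on $\T^2$. Then $k_\pi=\Lambda/\pi\Lambda$ is a field.
\end{itemize}
Let $\theta$ be the product of the distinct elements $\pi$. Then $E$ splits over $\Lambda[1/\theta]$. Let $\fr_\pi$ be the radical of $E/\pi E$. It is a nonzero free $k_\pi$-module of finite rank. Indeed, in the first case the kernel and the cokernel of $\Delta$ have equal dimension over each of the two fields, and duality exchanges the fields.

We will construct a half-space $E'$ which splits over $\Lambda[1/\theta]$ and for which the rank of each $\fr_\pi$ is smaller by one. After finitely many repetitions we then reach a half-space which splits over $\Lambda$.

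{\it Step 1. Norms.}

Let $\widehat\Lambda$ be the $\theta$-adic completion and let $B=\widehat\Lambda[1/\theta]=\prod_\pi B_\pi$. In the first case $B_\pi$ is a product of two fields exchanged by the involution. In the second case it is a complete discretely valued field with uniformizer $\pi$, and $(k_\pi)_h$ is the function field of the real curve $\pi=0$, which has no real points. By (W) and Hensel's lemma,
\begin{equation}\label{norm}
\mbox{every self-adjoint unit of }\widehat\Lambda\mbox{ has the form }\lambda\bar\lambda,\quad(\lambda\in\widehat\Lambda).
\end{equation}
This applies to $-1$, so each $B_\pi^n$ contains a hyperbolic pair. By (D) and example \ref{split}, $SU_n(B)$ is generated by transvections. Theorem \ref{SA} now gives
\begin{equation}\label{dense}
SU_n(\Lambda[1/\theta])\mbox{ is dense in }SU_n(B).
\end{equation}

{\it Step 2. Each $\pi$ has the form $|a|^2+|b|^2$ with $a,b\in\Lambda$.}

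By (\ref{norm}) there are $h\in\Lambda$ and $\pi'\in\Lambda_h$ with $1+|h|^2=\pi\pi'$. The matrix
$$H'=\begin{pmatrix}\pi&h\\ \bar h&\pi'\end{pmatrix}$$
has determinant $1$ and is positive definite on $\T^2$. We extend this form from $\Lambda$ to $R_2$. For a prime $\mathfrak p$ of height one in $R_2$, put $P_{\mathfrak p}=H'^{-1}(R_2)_{\mathfrak p}^2$ if $\mathfrak p=(z_j-c)$ with $|c|>1$, and $P_{\mathfrak p}=(R_2)_{\mathfrak p}^2$ otherwise. Almost all of these modules equal $(R_2)_{\mathfrak p}^2$, and $P_{\mathfrak p}$ is dual to $P_{\bar{\mathfrak p}}$ with respect to $H'$. So their intersection $P$ is a reflexive $R_2$-module which is self-dual for $H'$, and $\Lambda P=\Lambda^2$. As $R_2$ is regular of dimension two, $P$ is projective, hence free by (S). The theorem for $d=2$, applied to the Gram matrix of a basis of $P$, shows that $H'=X^*X$ over $\Lambda$. The upper left entry gives step 2.

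{\it Step 3. The choice of a new vector.}

Let $Q=z^{-1}E/E$, a finitely generated projective $\Lambda$-module. By proposition \ref{wold} we can identify $Q[1/\theta]$ with $W$, and $W$ with $\Lambda[1/\theta]^n$ and its standard form.

The form $[\cdot,\cdot]$ induces a pairing of $\fr_\pi$ with $Q/\pi Q$. Let $\fr$ be the component of $\fr_\pi$ over one of the fields in $k_\pi$. If $\fr$ paired to zero with $z^{-1}E$, then $z\fr$ would be orthogonal to $E$, so $z\fr\subset\fr$. This is impossible for a nonzero finite dimensional space of Laurent polynomials. By the Chinese remainder theorem there is therefore $u_0\in Q$ with
\begin{equation}\label{pair}
[\fr_\pi,u_0]=k_\pi\mbox{ for all }\pi.
\end{equation}

The element $u_0^*u_0$ of $\Lambda[1/\theta]$ is nonzero and self-adjoint. By (\ref{norm}) it equals $\theta_1\lambda\bar\lambda$, where $\lambda$ is a unit of $\widehat\Lambda$ and $\theta_1$ is a product of integral powers of the elements $\pi$. Elements of the form $|a|^2+|b|^2$ are closed under multiplication, and $\pi^{-1}=\pi|\pi^{-1}|^2$. So step 2 gives $u_1\in\Lambda[1/\theta]^n$ with $u_1^*u_1=\theta_1$.

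The vectors $u_1$ and $u_0/\lambda$ of $B^n$ have the same invertible norm. By Witt's extension theorem, or by linear algebra when $B_\pi$ is a product of fields, some $T\in U_n(B)$ maps the first to the second. As $n\geq2$, we can adjust $T$ on the orthogonal complement of $u_1$ so that $\det T=1$. By (\ref{dense}) we can approximate $T$ by $\gamma\in SU_n(\Lambda[1/\theta])$ so closely that $u=\gamma u_1$ lies in $u_0/\lambda+\theta\widehat Q$. Then $u\in Q[1/\theta]\cap\widehat Q=Q$. Moreover $u$ satisfies (\ref{pair}), and $u^*u=\theta_1$ is a unit of $\Lambda[1/\theta]$.

{\it Step 4. The new half-space.}

The last two properties show that $u$ is nonzero modulo every maximal ideal of $\Lambda$, so $\Lambda u$ is a direct summand of $Q$. Lift $u$ to $\tilde u\in z^{-1}E$ and put $E'=E\oplus\Lambda\tilde u$. This is a half-space, since $zE'\subset E$. Over $\Lambda[1/\theta]$ it is the orthogonal sum of $E$ and of a line in $W$ spanned by a vector of invertible norm, so it splits.

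Suppose that $x+a\tilde u$ is in the radical of $E'/\pi E'$, with $x\in E/\pi E$ and $a\in k_\pi$. Pairing with $\fr_\pi$ and using (\ref{pair}), we get $a=0$. Hence the new radical is $\{x\in\fr_\pi\,|\,[x,\tilde u]=0\}$, whose rank is one less than that of $\fr_\pi$.
\end{proof}

\begin{remark}
The hypothesis $d\leq3$ makes the rings $k_\pi$ products of function fields of curves, to which (W) and (D) apply. We do not assert theorem \ref{main} for $d\geq4$. The factor $X$ that we construct may have complex coefficients even when $H$ has real ones, and the proof gives no bound on its degree.
\end{remark}

\section{\label{Completion}A completion theorem for frames and wavelets}
We can now solve the matrix extension problem.

\begin{theorem}\label{complete}
Let $d\leq3$ and let $N$ be arbitrary.
\begin{enumerate}
\item[(i)] If $P\in M_N(R_d)$ and $P=P^*=P^2$, then $P=VV^*$ for a matrix $V$ over $R_d$ with $V^*V=1$.
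\item[(ii)] Every $N\times r$ matrix $V$ over $R_d$ with $V^*V=1$ consists of the first $r$ columns of a matrix in $U_N(R_d)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By (S), the modules $PR_d^N$ and $(1-P)R_d^N$ have bases, which we write as the columns of matrices $Y$ and $Y'$. The matrix $(Y\ Y')$ is invertible and $Y^*Y'=0$. So $H=Y^*Y$ is invertible over $R_d$, and it is positive definite on $\T^d$. Write $H=X^*X$ by theorem \ref{main}. Then $V=YX^{-1}$ satisfies (i). For (ii), apply (i) to $1-VV^*$.
\end{proof}

The first application is a version with finite supports of the dilation of normalized tight frames in \cite[section 4]{Dut}. Let $\mathcal X=\Z^d\times\{1,\dots,N\}$ and let $K$ be a positive definite map on $\mathcal X$ which is invariant under $\Z^d$. Suppose that the vectors $v_K(x)$ of its Kolmogorov representation form a normalized tight frame for their closed span $H_K$. Then $H_K$ can be identified with the range of a translation invariant projection $P$ on $\ell^2(\mathcal X)$, in such a way that $v_K(x)=Pe_x$. We say that $K$, or $P$, has \emph{finite range} if $K((k,j),(k',j'))=0$ whenever $|k-k'|$ is large.

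\begin{corollary}\label{wannier}
If $d\leq3$ and $K$ has finite range, then there are finitely supported vectors $w_1,\dots,w_N\in\ell^2(\mathcal X)$ and a number $r$ such that the $\Z^d$-translates of $w_1,\dots,w_r$ form an orthonormal basis for $H_K$, and those of $w_{r+1},\dots,w_N$ form an orthonormal basis for $H_K^\perp$.
\end{corollary}

\begin{proof}
The Fourier transform turns $P$ into a self-adjoint idempotent in $M_N(R_d)$. Apply theorem \ref{complete}(i) to it and to its complement, and take the Fourier coefficients of the columns.
\end{proof}

In the language of \cite{SHR}, every translation invariant strictly local projector in dimension at most three has a compactly supported orthonormal Wannier basis. Neither the unit cell nor the number of orbitals has to be enlarged.

Now let $A$ be an expansive $d\times d$ integer matrix and $N=|\det A|$. On $L^2(\R^d)$ define
$$Df(x)=\sqrt N f(Ax),\qquad T_kf(x)=f(x-k),\quad(k\in\Z^d).$$
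Functions $\varphi_1,\dots,\varphi_r$ are \emph{orthonormal scaling functions} if their integer translates are an orthonormal basis for a space $V_0$, and the spaces $V_j=D^jV_0$ increase with $j$, have dense union and have trivial intersection.

\begin{theorem}\label{wavelets}
Let $d\leq3$ and let $\varphi_1,\dots,\varphi_r$ be compactly supported orthonormal scaling functions for $A$. Then there are $(N-1)r$ functions $\psi_i$, each a finite linear combination of the functions $DT_k\varphi_l$, such that
$$\{D^jT_k\psi_i\,|\,j\in\Z,\ k\in\Z^d,\ 1\leq i\leq(N-1)r\}$$
is an orthonormal basis for $L^2(\R^d)$. In particular the wavelets have compact support and are as smooth as the scaling functions.
\end{theorem}

\begin{proof}
Let $\gamma$ run over a set of representatives of $\Z^d/A\Z^d$. The integer translates of the $Nr$ functions $DT_\gamma\varphi_l$ form an orthonormal basis for $V_1$. This identifies $V_1$ with $L^2(\T^d)^{Nr}$, and $T_k$ with multiplication by $z^k$. By compactness of the supports, each $\varphi_l$ has only finitely many nonzero coefficients in this basis. So the $\varphi_l$ are the columns of an $Nr\times r$ matrix $V$ over $R_d$, and the orthonormality of their translates says that $V^*V=1$.

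Complete $V$ by theorem \ref{complete}(ii). The new columns define functions $\psi_i$ whose translates are an orthonormal basis for $V_1\ominus V_0$. Finally, $L^2(\R^d)$ is the orthogonal sum of the spaces $D^j(V_1\ominus V_0)$.
\end{proof}

\begin{example}{\bf [Quadrature mirror filters]}
The translates of the scaling function need not be orthogonal for the completion to exist. Let $d\leq3$, let $z^A=(z^{Ae_1},\dots,z^{Ae_d})$, and let $\rho$ run over the $N$ points of $\T^d$ with $\rho^A=1$. Suppose $m_0\in R_d$ satisfies
$$m_0(1)=\sqrt N,\qquad\frac1N\sum_\rho|m_0(\rho z)|^2=1,\quad(z\in\T^d).$$
Write $m_0(z)=\sum_\gamma z^\gamma\mu_\gamma(z^A)$. The second condition says that $\sum_\gamma|\mu_\gamma|^2=1$. Completing the column $(\mu_\gamma)$, we obtain trigonometric polynomials $m_1,\dots,m_{N-1}$ for which the matrix $N^{-1/2}(m_i(\rho z))_{i,\rho}$ is unitary. This is the $d$-dimensional form of the condition on high-pass filters assumed in \cite[section 5]{Dut}. By the unitary extension principle \cite{RoSh}, the corresponding $N-1$ compactly supported wavelets generate a normalized tight frame for $L^2(\R^d)$.
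\end{example}

\end{document}
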